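\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\vr{\mathbf}
\def\E{\mathbb{E}}
\def\Remp{R_{\mathrm{emp}}}
\def\eps{\epsilon}

\title{The Capacity of the Oblivious Deletion Channel -- an individual channel approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study binary codes for a channel that deletes all but a fraction $\eps$ of the transmitted bits. The deleted positions are arbitrary and unknown to the receiver, but are chosen without seeing the codeword. For bit flips and erasures such an oblivious choice is no more harmful than a random one. For deletions, Guruswami and Li proved that the capacity is positive, and it remained open whether it is proportional to $\eps$, as it is for random deletions. We show that it is not, and that the loss is polylogarithmic: as $\eps\to0$, the capacity lies between $\eps/\log^{3+o(1)}(1/\eps)$ and $\eps/\log^{3/2-o(1)}(1/\eps)$. We also characterize the capacity for every $\eps$ as a limit of finite max-min problems with an explicit error bound, and prove that common randomness does not increase it. The coding theorem is obtained by regarding the deletions as an individual channel in the sense of Lomnitz and Feder.
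\end{abstract}

\section{Introduction}

This paper concerns the oblivious deletion channel \cite{GL}. An encoder sends a word $\vr x\in\{0,1\}^n$. An adversary, who knows the code but does not see $\vr x$, chooses a set $S$ of at least $\eps n$ positions. The decoder receives the bits of $\vr x$ in these positions, in their original order, without the positions themselves. No probability law is assumed for $S$. We would like to know the highest rate at which the message can be recovered for every $S$.

The difficulty is best seen by comparison with the binary additive channel. If an oblivious adversary flips a fraction $p<\frac12$ of the bits, the capacity is $1-h(p)$, as for independent flips \cite{CN,Langberg}. With common randomness the reason is simple: a secret permutation of the positions turns any error pattern into a random one. For deletions, the receiver cannot undo such a permutation. When bits survive independently with probability $\eps$, Mitzenmacher and Drinea \cite{MD} attain the rate $\eps/9$ with codewords made of runs whose length is of order $1/\eps$. An oblivious adversary who keeps the first $\eps n$ positions leaves only about $\eps^2n$ of these runs. A good code must therefore work at all spacings of the surviving positions at once.

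Guruswami and Li \cite{GL} showed that a positive rate is nevertheless attainable for every $\eps>0$. The rate of their construction decays faster than any power of $\eps$, while the erasure channel gives the upper bound $\eps$. This leaves several questions open. Is the capacity the same as for random deletions, or at least of order $\eps$? If not, how large is it? Does it depend on the randomness available to the encoder and the decoder?

Our objective is to answer these questions. We start from the individual channel framework of Lomnitz and Feder \cite{LF}. Their idea is to hold the output $\vr y$ fixed and use only the known distribution $Q$ of the input. Then $\frac1n\log\frac{P(\vr x|\vr y)}{Q(\vr x)}$ is an attainable rate for any conditional distribution $P$, whether or not it describes the channel. The best of many candidates $P$ may be used, at a cost equal to the logarithm of their number. Here the candidates are coarse descriptions of the alignment between $\vr x$ and $\vr y$.

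\section{Overview}

Section~\ref{sec:def} defines the channel and three kinds of codes, and restates the result of \cite{LF} that we use.

In Section~\ref{sec:cap} we characterize the capacity $C(\eps)$. Theorem~\ref{th:cap} shows that it is the same for the three kinds of codes, and is within $\frac1b\log(2b+2)$ of a max-min mutual information over blocks of $b$ bits. The remaining sections determine its behavior for small $\eps$. With $L=\lceil\log(1/\eps)\rceil$, the result is
\begin{equation}\label{eq:main}
c_1\,\frac{\eps}{L^3(\log L)^8}\;\le\;C(\eps)\;\le\;c_2\,\eps\left(\frac{\log L}{L}\right)^{3/2}
\end{equation}
for absolute constants $c_1,c_2>0$ and all sufficiently small $\eps$. In particular, the capacities for random and for oblivious deletions differ by an unbounded factor.

The upper bound is Theorem~\ref{th:upper} in Section~\ref{sec:upper}. The adversary may space the surviving bits at any of about $L$ scales. A binary word cannot vary much at every scale, so at some scale the output depends only weakly on the input. Applying this observation twice gives the exponent $3/2$.

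The lower bound follows from the scheme of Section~\ref{sec:scheme} (Theorem~\ref{th:scheme}). In each frame the encoder privately guesses three scales. Whatever $S$ is, the guesses succeed often enough, and wrong guesses seldom produce false symbols. The scheme can also be superimposed on another code, which is how we remove common randomness in Theorem~\ref{th:cap}.

Two remarks on scope are in order. We are concerned with rates only, and do not optimize constants or complexity. Also, \eqref{eq:main} does not determine the exact power of $L$.

\section{Definitions}\label{sec:def}

\subsection{Notation}
Logarithms are in base 2, $h(\cdot)$ is the binary entropy function, and $[n]=\{1,\ldots,n\}$. For $S\subseteq[n]$, $\vr x_S$ is the string of the bits of $\vr x$ indexed by $S$. The empirical mutual information of two sequences is denoted $\hat I$. A \emph{cell of scale $j$} is an interval $\{a2^j+1,\ldots,(a+1)2^j\}$, with $a\ge0$ an integer.

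\subsection{Codes and capacities}
\begin{definition}[Pattern]
A pattern is a set $S\subseteq[n]$. It is admissible if $|S|\ge\eps n$. On input $\vr x$ the channel outputs $\vr y=\vr x_S$.
\end{definition}

\begin{definition}[Codes]
In a \emph{deterministic} code the codeword is a function of the message. In a \emph{stochastic} code it also depends on private randomness of the encoder. In a \emph{randomized} code the encoder and the decoder have common randomness. The error probability of a stochastic code is maximized over messages and admissible patterns. For the other two kinds it is averaged over messages and then maximized over admissible patterns.
\end{definition}

\begin{definition}[Capacity]
$C_{\rm det}(\eps)$, $C_{\rm sto}(\eps)$ and $C_{\rm ran}(\eps)$ are the suprema of the rates at which codes of the respective kinds have error probability tending to zero as $n\to\infty$.
\end{definition}

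\subsection{Rate functions}
The next lemma combines the sufficient condition, the conditional form and the rule for maxima of rate functions in \cite{LF}.

\begin{lemma}[Lomnitz and Feder]\label{lem:LF}
Let $Q$ be a distribution on a finite set of inputs, let $P_1,\ldots,P_T$ be conditional distributions of the input given the output, and put
\[
\Remp(\vr x,\vr y)=\max_{i\le T}\frac1n\log\frac{P_i(\vr x|\vr y)}{Q(\vr x)} .
\]
Then for every $\vr y$ and $\rho$, \ $Q\{\Remp(\vr X,\vr y)\ge\rho\}\le T2^{-n\rho}$.
\end{lemma}
\begin{proof}
Each ratio $P_i(\vr X|\vr y)/Q(\vr X)$ has mean at most 1. Apply Markov's inequality and the union bound.
\end{proof}

Thus, among $M$ independent codewords drawn from $Q$, the probability that one which was not sent reaches the threshold $\rho$ is at most $MT2^{-n\rho}$. This holds however $\vr y$ was produced from the transmitted word.

\subsection{Discussion}\label{sec:disc}
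The three capacities satisfy
\begin{equation}\label{eq:order}
C_{\rm sto}\le C_{\rm det}\le C_{\rm ran}.
\end{equation}
The second inequality is immediate. For the first, take a stochastic code of positive rate with $M$ messages, and fix its randomness independently for each message. For a given $S$, Hoeffding's inequality shows that the average error exceeds its mean by $1/n$ with probability at most $e^{-2M/n^2}$. There are only $2^n$ patterns, so some choice is good for all of them.

In constructions we may take $n$ to be a multiple of a fixed integer $F$. For other lengths, pad the codeword with fewer than $F$ zeros and let the decoder discard the last $F$ bits it receives. This only requires designing the code for an arbitrary $\eps'<\eps$.

\section{A characterization of the capacity}\label{sec:cap}

\subsection{The capacity formula}
For a positive integer $b$ define
\begin{equation}\label{eq:Cb}
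C_b(\eps)=\frac1b\,\max_{Q_b}\ \min_{\mu:\ \E_\mu|s|\ge\eps b} I(X;X_s),
\end{equation}
where $X\sim Q_b$ takes values in $\{0,1\}^b$, and $s\sim\mu$ is an independent random subset of $[b]$. The function $C_b$ is continuous on $(0,1)$, since a small increase in $\eps$ can be met by mixing $\mu$ with the pattern $[b]$.

\begin{theorem}\label{th:cap}
For every $\eps\in(0,1)$ the capacities $C_{\rm det}$, $C_{\rm sto}$ and $C_{\rm ran}$ have a common value $C(\eps)$. For every $b\ge1$,
\begin{equation}\label{eq:sandwich}
C_b(\eps)-\frac{\log(2b+2)}{b}\le C(\eps)\le C_b(\eps).
\end{equation}
\end{theorem}

In particular $C(\eps)=\lim_b C_b(\eps)$, and it can be computed to any prescribed accuracy. The gap in \eqref{eq:sandwich} is the term $\frac1n\log T$ of Lemma~\ref{lem:LF}.

\subsection{Proof of Theorem~\ref{th:cap}}
\subsubsection{Upper bound (converse)}
The mutual information in \eqref{eq:Cb} is concave in $Q_b$ and convex in $\mu$. By the minimax theorem, some feasible $\mu$ gives $I(X;X_s)\le bC_b$ for all $Q_b$. Mix it with the pattern $[b]$, with weight $\gamma>0$. Then $\E|s|>\eps b$, and $I(X;X_s)\le b(C_b+\gamma)$ for all $Q_b$.

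Apply this distribution independently to successive blocks of $b$ bits. The resulting pattern is admissible with probability tending to 1. If the decoder is told the block boundaries in $\vr y$, it sees a discrete memoryless channel of capacity at most $b(C_b+\gamma)$ per block. Fano's inequality gives $C_{\rm ran}\le C_b+\gamma$, and hence $C_{\rm ran}\le C_b$.

\subsubsection{Lower bound with common randomness (direct)}
Let $Q_b$ attain \eqref{eq:Cb}, let $N=n/b$, and draw the codewords independently from $Q=Q_b^N$. A \emph{parsing} of $\vr y$ divides it into $N$ consecutive strings of lengths between $0$ and $b$, and complements some of them. Call the results $y_1,\ldots,y_N$, and call the input blocks $x_1,\ldots,x_N$. For each parsing and each conditional type $V$ define
\[
P(\vr x|\vr y)=\prod_{k=1}^N V(x_k|y_k).
\]
If the prescribed lengths do not sum to $|\vr y|$, take $P=Q$. For fixed $b$ there are $T\le(2b+2)^N N^{O(1)}$ candidates. Choosing $V$ to be the empirical conditional distribution shows that the rate function of Lemma~\ref{lem:LF} satisfies, for every parsing,
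\begin{equation}\label{eq:emi}
\Remp(\vr x,\vr y)\ge\tfrac1b\,\hat I(x_1^N;y_1^N).
\end{equation}

Fix an admissible $S$. Let $s_k$ be its restriction to block $k$, and let $\mu$ be the empirical distribution of the $s_k$. This $\mu$ is feasible in \eqref{eq:Cb}. The blocks $X_k$ are independent. By Chebyshev's inequality, the joint type of the pairs $(X_k,(X_k)_{s_k})$ is therefore within $o(1)$ of the law of $(X,X_s)$, in probability and uniformly in $S$.

For later use, allow the codeword to be modified before the deletions: any blocks may be complemented, and at most $2\delta N$ blocks may be overwritten. The parsing that follows the true boundaries and undoes the complementation has a joint type within $2\delta+o(1)$ of the same law, in total variation. Mutual information is uniformly continuous. Hence for each $\gamma>0$ and all small enough $\delta$, \eqref{eq:emi} gives $\Remp\ge C_b-\gamma$ for the transmitted codeword, with probability tending to 1.

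The decoder outputs the unique codeword reaching this threshold. By Lemma~\ref{lem:LF}, at the rate
\begin{equation}\label{eq:R}
R=C_b-\frac{\log(2b+2)}b-2\gamma
\end{equation}
its error probability tends to zero, uniformly in the message and in $S$. This proves \eqref{eq:sandwich} for $C_{\rm ran}$.

\subsubsection{Removing the common randomness}
We use Ahlswede's elimination technique \cite{Ahlswede}. Its usual last step sends the index of a codebook in a short prefix, which the adversary could here delete. We use Theorem~\ref{th:scheme} instead, whose proof does not rely on the present section.

Let $b$ be a power of two. Choose $L$ so large that Theorem~\ref{th:scheme} applies and $\delta=1/L$ is small enough for the preceding argument. That theorem conveys a linear number of bits by modifying an arbitrary background word. The modification complements blocks of $b$ bits and overwrites each frame, of fixed length, independently with probability $\delta$. With probability tending to 1, at most $2\delta N$ blocks are overwritten.

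Draw $n^2$ independent codebooks of rate \eqref{eq:R}. The encoder privately selects an index $k\in[n^2]$ uniformly. It uses the codeword of its message in codebook $k$ as the background, and conveys $k$ by Theorem~\ref{th:scheme}. The decoder first recovers $k$ and then decodes with codebook $k$.

The first step fails with vanishing probability, whatever the codebooks are. For a fixed message and pattern, the error probabilities of the second step, given the correct index, are $n^2$ independent variables in $[0,1]$ whose means vanish uniformly. Their average exceeds its mean by $n^{-1/4}$ with probability at most $e^{-2n^{3/2}}$. There are at most $4^n$ pairs of a message and a pattern, so some choice of codebooks is good for all of them. Thus $C_{\rm sto}\ge R$. Letting $\gamma\to0$ and $b\to\infty$ gives $C_{\rm sto}\ge C_{\rm ran}$, and \eqref{eq:order} completes the proof. \hfill$\Box$

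\section{An asymptotic upper bound}\label{sec:upper}

By Theorem~\ref{th:cap} it suffices to choose one $b$ and to find, for every $Q_b$, a feasible $\mu$ that makes $I(X;X_s)$ small. Let $\eps$ be small and $\lambda=\lfloor\frac12\log(1/\eps)\rfloor$. Let $\kappa=2^k$ be the power of two satisfying
\[
\sqrt{\lambda\log\lambda}\le\kappa<2\sqrt{\lambda\log\lambda},
\]
and put $g=4k$, $g'=2\kappa\ge g$ and $b=2^{2\lambda+k+g'}$. Fix $Q_b$, and let $X\sim Q_b$.

We use the following fact in the choice of both scales. If $a_0\le a_1\le\cdots$ lie in an interval of length $\Delta$, then
\begin{equation}\label{eq:tele}
\sum_{j=0}^{\lambda-1}(a_{j+q}-a_j)\le q\Delta ,
\end{equation}
because each increment $a_{j+1}-a_j$ is counted at most $q$ times.

\subsection{The first scale}
Let $d(u)$ be the fraction of ones of $X$ in a cell $u$. Let $h_i$ be the average of $\E\,h(d(u))$ over the cells of scale $i$. By concavity, $h_i$ is non-decreasing, and it lies in $[0,1]$. By \eqref{eq:tele} we can fix $i<\lambda$ with
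\begin{equation}\label{eq:first}
h_{i+k}-h_i\le k/\lambda .
\end{equation}

A \emph{probe} of a cell $u$ of scale $i+k$ keeps one uniformly chosen position in each of its $\kappa$ subcells of scale $i$, independently. Given $X$, its outcome $Z\in\{0,1\}^\kappa$ has a product distribution $P_u$. A probe of a larger cell $v$ is a probe of a uniformly chosen subcell of scale $i+k$. Its distribution $P_v$ is the average of the corresponding $P_u$.

Let $W$ be the number of ones in $Z$. Let $\alpha_j$ and $\beta_j$ be the averages, over the cells $v$ of scale $i+k+j$, of
\[
\E\,H_{P_v}(W)\qquad\text{and}\qquad \E\,H_{P_v}(Z|W),
\]
respectively. Both entropies are concave in $P_v$, so both sequences are non-decreasing. Clearly $0\le\alpha_j\le k+1$.

The sequence $\beta_j$ has a much smaller range. It is bounded above by $\beta^*=\E\log\binom\kappa W$, where the expectation includes the average over cells and therefore does not depend on $j$. The difference $\beta^*-\beta_0$ is the mean divergence of the conditional law of $Z$ given $W$, under $P_u$, from the uniform law on strings of weight $W$. Every i.i.d.\ distribution has this uniform conditional law. The chain rule and \eqref{eq:first} give, averaging over $u$,
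\begin{equation}\label{eq:beta}
\beta^*-\beta_0\le\E\,D\big(P_u\,\big\|\,\mathrm{Ber}(d(u))^{\kappa}\big)=\kappa(h_{i+k}-h_i)\le\frac{\kappa k}{\lambda}.
\end{equation}

\subsection{The second scale}
Apply \eqref{eq:tele} to both sequences and add. There is $j<\lambda$ with
\begin{equation}\label{eq:second}
(\alpha_{j+g}-\alpha_j)+(\beta_{j+g'}-\beta_j)\le\frac{g(k+1)}{\lambda}+\frac{g'\kappa k}{\lambda^2}=O\!\left(\frac{\log^2\lambda}{\lambda}\right).
\end{equation}
There are $\nu=b2^{-(i+k+j)}$ cells of scale $i+k+j$. Probing all of them independently keeps $\nu\kappa=b2^{-(i+j)}\ge\eps b$ positions. Let $\mu$ do this with probability $\theta=\eps b/(\nu\kappa)$, and otherwise keep nothing. Then $\mu$ is feasible, and
\[
I(X;X_s)=\theta\, I(X;Z_1^\nu),\qquad H(Z_1^\nu|X)=\nu(\alpha_j+\beta_j).
\]

It remains to bound $H(Z_1^\nu)=H(W_1^\nu)+H(Z_1^\nu|W_1^\nu)$. Consider the $2^g$ probes inside a cell $v$ of scale $i+k+j+g$. Their weights can be described by their type, which takes at most $(\kappa+1)(g+1)$ bits, and an index in the type class, which takes at most $2^g$ times the empirical entropy. Given $X$, the mean of the empirical distribution of these probes is $P_v$. By concavity, and after summing over $v$,
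\[
H(W_1^\nu)\le\nu\big(\alpha_{j+g}+(\kappa+1)(g+1)2^{-g}\big).
\]
For the second term use groups of $2^{g'}$ probes. Given the weights, describe the type of the $Z$'s in each group and an index in the conditional type class. The same argument gives
\[
H(Z_1^\nu|W_1^\nu)\le\nu\big(\beta_{j+g'}+2^\kappa(g'+1)2^{-g'}\big).
\]
With our choice of $g$ and $g'$, both correction terms are $o(1/\lambda)$. Together with \eqref{eq:second} this yields
\[
\frac1b I(X;X_s)\le\frac{\theta\nu}{b}\,O\!\left(\frac{\log^2\lambda}{\lambda}\right)=\frac{\eps}{\kappa}\,O\!\left(\frac{\log^2\lambda}{\lambda}\right),
\]
with constants independent of $Q_b$. We have proved the following.

\begin{theorem}\label{th:upper}
There is an absolute constant $c_2$ such that, for all sufficiently small $\eps$,
\[
C(\eps)\le c_2\,\eps\left(\frac{\log\log(1/\eps)}{\log(1/\eps)}\right)^{3/2}.
\]
\end{theorem}

\begin{corollary}
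No family of codes for oblivious deletions has rate $\Omega(\eps)$ as $\eps\to0$, even with common randomness. The ratio of $C(\eps)$ to the capacity of the channel that keeps each bit independently with probability $\eps$ tends to zero.
\end{corollary}

The second claim holds because the latter capacity is at least $\eps/9$ \cite{MD}.

\section{Coding at unknown scales}\label{sec:scheme}

Locating a surviving symbol in the codeword costs about $L$ bits, so we need symbols that are several times that long. We build them in three stages. The density of ones in a small cell conveys a letter of $O(\log\log L)$ bits. The letters found in a medium cell convey a word of $O(\log L)$ bits. The words found in a large cell convey a symbol of $6L$ bits. None of these stages requires the decoder to know which positions survived inside a cell.

\subsection{The scheme}
\subsubsection{Parameters}
Let $L$ be a large integer, $\eps\ge2^{-L}$ and $\delta\in[1/L,1]$. Let $b\le\log L$ be a power of two. With $\ell=\lceil\log L\rceil$, set
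\begin{gather*}
J=2L,\qquad D=6L,\qquad \Lambda=L^6,\\
A=27\ell,\qquad B=r=2A,\qquad K=160B^2\ell,\qquad U=2A^2,\\
N_1=(r^2+1)K,\qquad N_2=4U+1,\qquad N_3=20\ell D,\\
G=8N_1N_2N_3J^3=O(L^4\ell^8),\qquad m=\lceil\eps n\rceil,\qquad t=\lceil\delta m/(4G)\rceil .
\end{gather*}
A \emph{frame} is a cell of scale $J$, and $n$ is a multiple of $2^J$. The limit $n\to\infty$ is taken with $L,\eps,\delta$ fixed.

\subsubsection{The outer code}
Let $\Sigma=\{0,1\}^D$. For $\vr c,\vr c'\in\Sigma^n$, say that $\vr c'$ \emph{shadows} $\vr c$ if there are $i_1\le\cdots\le i_t$ and $j_1<\cdots<j_t$ such that $c_{i_k}=c'_{j_k}$ for all $k$.

\begin{lemma}\label{lem:outer}
For large $L$ and $n$ there are $2^{Lt}$ words in $\Sigma^n$, none of which shadows another.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:LF} with $\vr c$ as the output and $Q$ uniform on $\Sigma^n$. For each choice of the indices, let $P(\cdot|\vr c)$ be uniform on the words satisfying the $t$ equalities. On these words $P/Q=2^{Dt}$. Since $n/t\le4GL2^L$, the number of choices is at most $\binom{2n}t^2\le(2en/t)^{2t}\le2^{4Lt}$. A random $\vr c'$ thus shadows any given $\vr c$ with probability at most $2^{-2Lt}$. Among $2^{Lt}$ random words, the expected number of ordered shadowing pairs is less than 1.
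\end{proof}

\subsubsection{The encoder}
The encoder is given an outer codeword $\vr c$ and a background word in $\{0,1\}^n$. All of its random choices are independent. Each frame is \emph{active} with probability $\delta$, and is otherwise \emph{idle}.

An idle frame carries the background. Its cells of length $b$ are called \emph{small}, and each is complemented with probability $\frac12$.

An active frame draws $1\le j_1<j_2<j_3\le J$ uniformly. Its cells of these scales are called \emph{small}, \emph{medium} and \emph{large}, respectively, and are filled as follows.
\begin{itemize}
\item A large cell that starts at position $i$ has the \emph{symbol} $c_i$. It draws a uniform \emph{tag} $\tau\in\{0,1\}^{25\ell}$.
\item A medium cell draws a uniform index $p\in[D]$. If its large cell has tag $\tau$ and symbol $z$, its \emph{word} $\omega$ is $(\tau,p,z_p)$, written as a string of $A$ bits.
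\item A small cell draws a uniform index $a\in[A]$ and a uniform sign $\sigma\in\{\pm1\}$. If its medium cell has word $\omega$, its \emph{letter} is $(a,\omega_a)$. We identify the $2A$ letters with the numbers $u\in[B]$, and call $\sigma u$ the \emph{level} of the cell. Each bit of the cell equals 1 with probability $\frac12(1+\sigma u/B)$, independently.
\end{itemize}
A letter $(a,\beta)$ \emph{agrees} with a word $\omega$ if $\omega_a=\beta$.

\subsubsection{The decoder}
The decoder keeps the first $m$ bits of $\vr y$ and cuts them into consecutive \emph{pieces} of $K$ bits. The \emph{reading} of a piece whose fraction of ones is $f$ is the integer nearest to $B(2f-1)$, with ties resolved toward zero.

A \emph{short mark} is a run of $r$ consecutive pieces with the same nonzero reading. A \emph{long mark} is such a run of $r^2$ pieces. Marks need not be maximal runs. The sign and the absolute value of the reading are the sign and the letter of the mark.

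A \emph{window} is an interval of at most $\Lambda$ of the $m$ bits.
\begin{itemize}
\item A window \emph{displays the word} $\omega$ if it contains $U$ disjoint long marks with alternating signs, and the letter of every short mark in it agrees with $\omega$.
\item A window \emph{displays the symbol} $z$ if there is a tag $\tau$ such that, for every $p\in[D]$, some subwindow displays the word $(\tau,p,z_p)$.
\end{itemize}
An outer codeword is \emph{accepted} if some subsequence of it of length $2t$ is displayed, in order, by $2t$ disjoint windows. The decoder outputs the accepted codeword if there is exactly one.

\subsection{The performance of the scheme}
\begin{theorem}\label{th:scheme}
There are absolute constants $c>0$ and $L_0$ such that, for $L\ge L_0$ and parameters as above, the scheme conveys at least
\[
c\,\frac{\delta\eps n}{L^3(\log L)^8}
\]
bits. Its error probability tends to zero as $n\to\infty$, uniformly over messages, admissible patterns and background words.
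\end{theorem}

\begin{corollary}
The lower bound in \eqref{eq:main} holds. Consequently $C(\eps)=\eps/\log^{\Theta(1)}(1/\eps)$ as $\eps\to0$.
\end{corollary}

For the corollary, take $\delta=1$ and design the scheme for the fraction $\eps/2$, with $L=\lceil\log(2/\eps)\rceil$. Section~\ref{sec:disc} covers all block lengths, and Theorem~\ref{th:upper} gives the other direction.

\subsection{Proof of Theorem~\ref{th:scheme}}
The number of message bits is $Lt\ge\delta\eps nL/(4G)$, as claimed. Fix the message, the background and $S$. Since the decoder discards later bits, we may assume $|S|=m$. A cell \emph{contributes} the bits of $\vr y$ that come from its positions in $S$. Throughout, $L$ is sufficiently large.

\subsubsection{Faulty windows}
A piece is \emph{pure} if its $K$ bits and the following bit of $\vr y$ all come from one small cell. Otherwise it is \emph{mixed}. Consecutive pure pieces come from the same cell. Idle frames contribute no pure pieces, because $b\le K$. A small cell is \emph{solid} in a window if it contributes at least $r$ pure pieces to that window. These notions depend only on $S$ and the \emph{layout}, that is, the choice of active frames and of their scales.

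Call a window $I$ \emph{faulty} if one of the following occurs.
\begin{enumerate}
\item[(F1)] The reading of a pure piece in $I$ differs from the level of its cell.
\item[(F2)] Among the mixed pieces of $I$, some $r$ successive ones have the same nonzero reading.
\item[(F3)] For some subwindow and some $\omega\in\{0,1\}^A$, at least $U$ cells are solid in the subwindow, all solid cells have letters agreeing with $\omega$, and none of them lies in a medium cell whose word is $\omega$.
\item[(F4)] Two large cells that contribute to $I$ have the same tag.
\end{enumerate}

\begin{lemma}\label{lem:fault}
Given any layout, each window is faulty with probability at most $L^{-12}$.
\end{lemma}
\begin{proof}
A pure piece is misread only if its fraction of ones deviates from its mean by at least $1/(4B)$. By Hoeffding's inequality, (F1) has probability at most $2\Lambda e^{-K/(8B^2)}=2\Lambda e^{-20\ell}$.

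For (F2), condition also on all letters. The contents of the small cells, including those of idle frames, are then independent, and each has a distribution invariant under complementation. Take $r$ successive mixed pieces. A cell boundary occurs inside or just after each mixed piece that is followed by another piece. Hence the first, third, fifth, and so on, involve disjoint sets of small cells. Their $r/2$ readings are independent and symmetric about zero. So (F2) has probability at most $\Lambda2^{1-r/2}$.

For (F3), condition on the words of the medium cells. A small cell whose medium cell has a word other than $\omega$ draws a letter agreeing with $\omega$ with probability at most $1-1/A$. These draws are independent. So (F3) has probability at most $\Lambda^22^A(1-1/A)^U\le\Lambda^22^{-A}$.

Finally, (F4) has probability at most $\Lambda^22^{-25\ell}$. Each of the four bounds is at most $L^{-13}$.
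\end{proof}

\begin{lemma}\label{lem:sound}
If a window is not faulty and displays a symbol $z$, then $z$ is the symbol of a large cell that contributes to the window.
\end{lemma}
\begin{proof}
Suppose that a subwindow displays a word $\omega$. A long mark in it has fewer than $r$ mixed pieces, since (F2) does not occur. It therefore contains $r$ consecutive pure pieces. These come from a solid cell, whose level is the reading of the mark, since (F1) does not occur. The $U$ long marks have alternating signs, so they give $U$ distinct solid cells.

Conversely, every solid cell produces a short mark with its own letter. All these letters therefore agree with $\omega$. Since (F3) does not occur, $\omega$ is the word of a medium cell that contributes to the subwindow.

Apply this to the $D$ words $(\tau,p,z_p)$. They have a common tag and (F4) does not occur, so they all come from one large cell. Its symbol is $z$.
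\end{proof}

\subsubsection{Cells that deliver their symbols}
In an active frame, call a small cell \emph{heavy} if it contributes at least $N_1$ bits. Call a medium cell heavy if it contains at least $N_2$ heavy small cells, and a large cell heavy if it contains at least $N_3$ heavy medium cells.

A heavy large cell is \emph{complete} if the indices of its first $N_3$ heavy medium cells cover $[D]$, and in each of these medium cells the signs of the first $N_2$ heavy small cells change at least $U$ times. Given the layout, a heavy large cell fails to be complete with probability at most
\begin{equation}\label{eq:complete}
De^{-N_3/D}+N_3e^{-U/2}\le0.1 .
\end{equation}
The second term is Hoeffding's bound for the $4U$ independent sign comparisons in each medium cell.

\begin{lemma}\label{lem:complete}
If the bits contributed by a complete large cell form a window that is not faulty, then this window displays the symbol of the cell.
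\end{lemma}
\begin{proof}
Consider the subwindow contributed by one of the $N_3$ medium cells above. Each heavy small cell contributes at least $r^2$ pure pieces, which are read correctly and form a long mark. The sign changes give $U$ such marks with alternating signs. Every short mark in the subwindow contains a pure piece, since (F2) does not occur. Its letter is thus the letter of a small cell of this medium cell. So the subwindow displays the word of the medium cell. The words obtained in this way have a common tag, and their indices cover $[D]$.
\end{proof}

\subsubsection{The number of heavy cells}
The next lemma is the reason that random scales work for every pattern.

\begin{lemma}\label{lem:tree}
Let $\mathcal P$ be a set of cells of scale $j$ in a frame, and let $N\ge2$. At least $|\mathcal P|/(2N)-1$ cells in the frame, of scales greater than $j$, contain $N$ or more members of $\mathcal P$.
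\end{lemma}
\begin{proof}
We may assume $|\mathcal P|\ge N$, so that the frame itself is such a cell. Assign each member of $\mathcal P$ to the smallest such cell containing it. The member lies in a half of that cell which has fewer than $N$ members. Each cell is therefore assigned fewer than $2N$ members.
\end{proof}

Consider a frame that contains $m_f$ positions of $S$. Let $H_1(j_1)$, $H_2(j_1,j_2)$ and $H_3(j_1,j_2,j_3)$ be the numbers of heavy small, medium and large cells it would have with the indicated scales. Three applications of Lemma~\ref{lem:tree} give
\[
\sum_{j_1}H_1\ge\frac{m_f}{2N_1}-1,\qquad
\sum_{j_2>j_1}H_2\ge\frac{H_1}{2N_2}-1,\qquad
\sum_{j_3>j_2}H_3\ge\frac{H_2}{2N_3}-1 .
\]
Hence
\[
\sum_{j_1<j_2<j_3}H_3\ge\frac{m_f}{8N_1N_2N_3}-(1+J+J^2).
\]
Each triple is chosen with probability at least $J^{-3}$. An active frame thus has at least $m_f/G-1$ heavy large cells on average. There are $n2^{-J}\le m2^{-L}$ frames. By \eqref{eq:complete}, the expected number of complete cells is at least
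\begin{equation}\label{eq:count}
0.9\,\delta\left(\frac mG-m2^{-L}\right)\ge0.8\,\frac{\delta m}{G}.
\end{equation}

\subsubsection{Conclusion of the proof}
There are at most $m\Lambda$ windows, so by Lemma~\ref{lem:fault} the expected number of faulty ones is at most $m/L^6$. The numbers of complete cells and of faulty windows are functions of the independent random choices in the frames. Changing the choices in one frame changes each number by at most a constant depending on $L$. By McDiarmid's inequality and \eqref{eq:count}, with probability tending to 1 there are at least $0.7\delta m/G$ complete cells and at most $2m/L^6$ faulty windows. The convergence is uniform in the message, the background and $S$. Assume that this event occurs.

At most $m/L^6$ large cells contribute more than $\Lambda$ bits. Since $\delta\ge1/L$ and $G=O(L^4\ell^8)$, we have $3m/L^6\le0.1\delta m/G$. By Lemma~\ref{lem:complete}, at least $0.6\delta m/G\ge2t$ large cells have their symbols displayed, in order, by disjoint windows. The transmitted codeword $\vr c$ is therefore accepted.

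Suppose that another codeword $\vr c'$ is accepted. There are at most $2m/L^6\le t$ faulty windows, so at least $t$ of its $2t$ windows are not faulty. By Lemma~\ref{lem:sound}, each of these displays the symbol of a large cell that contributes to it. The windows are disjoint and ordered, so the starting positions of these cells are non-decreasing. Thus $\vr c'$ shadows $\vr c$, contrary to Lemma~\ref{lem:outer}. \hfill$\Box$

\section{Comments \& further research}

\subsection{Comparison with previous results and techniques}
The closest earlier result is that of Guruswami and Li \cite{GL}, who proved that $C_{\rm sto}$ and $C_{\rm det}$ are positive for all $\eps$. To our knowledge, neither a rate polynomial in $\eps$ nor an upper bound $o(\eps)$ was known. Con and Li \cite{CL} study the opposite regime, in which the number of oblivious deletions is constant.

Formula \eqref{eq:Cb} is the random code capacity of an arbitrarily varying channel on blocks \cite{BBT,CN}. Passing to blocks with revealed boundaries is standard for random deletions \cite{Dobrushin,FD}. The decoding rule and its analysis for a fixed output are from \cite{LF}. The additional step in Theorem~\ref{th:cap} is to convey the codebook index at negligible cost, when the adversary may delete any short part of the codeword.

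Finding a scale at which a sequence is nearly homogeneous by a telescoping argument is a known device. It appears in the regularity lemma for words \cite{APP}, in prediction \cite{Drucker}, and in the study of worst-case deletions \cite{GHL}. Section~\ref{sec:upper} applies it to the input and then to the distribution of the probes. Words that oscillate at several scales were used in \cite{BM,GL}. Conveying information by a density, and attaching indices to unordered fragments, are familiar from permutation channels and DNA storage \cite{Makur,SH}.

\subsection{Open questions}
Our bounds place the power of $\log(1/\eps)$ between $3/2$ and $3$, and we have no reason to believe that either endpoint is exact. We also do not know whether the oblivious capacity is strictly below the capacity for random deletions at every $\eps\in(0,1)$. Finally, the outer code of Lemma~\ref{lem:outer} is obtained by a random choice, and we have not pursued an efficient construction.

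\end{document}
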